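\documentclass[a4paper,10pt,reqno]{amsart}

\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\df}{\mathrm{d}}
\newcommand{\Nil}{\mathrm{Nil}_3}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\Sec}{sec}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title[Failure of Efimov's theorem in Riemannian three-manifolds]{Efimov's theorem fails in every three-manifold with a negative sectional curvature}
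\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By Efimov's theorem, no complete surface in $\R^3$ has Gauss curvature bounded above by a negative constant. We show that this is false in every Riemannian $3$-manifold with a single negatively curved tangent plane. More precisely, if some plane at a point $p$ has sectional curvature less than $c$, then every small ball about $p$ contains a complete, properly embedded surface with Gauss curvature $K<c$. We also prove that a closed $3$-manifold contains a closed immersed surface of negative curvature if and only if it has a negative sectional curvature somewhere, and that the minimum of the sectional curvature is the infimum of $\max K$ over immersed surfaces of genus three. As applications, we obtain properly embedded counterexamples to Efimov's theorem in the Heisenberg group, and closed embedded surfaces of negative curvature in Berger spheres of positive Ricci curvature.
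\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The best known obstructions to immersing a Riemannian surface isometrically in a $3$-manifold concern negative curvature. Hilbert~\cite{Hilbert} proved that the hyperbolic plane cannot be immersed in $\R^3$, and Efimov~\cite{Efimov} extended this to all complete surfaces whose Gauss curvature satisfies $\sup K<0$, see also~\cite{Klotz}. It is natural to ask in which other ambient spaces this is true. We will say that \emph{Efimov's theorem holds} in a Riemannian $3$-manifold $X$ if no complete surface with $\sup K<0$ can be isometrically immersed in $X$. Along with this question come two others: how negative $\sup K$ can be, and which $3$-manifolds contain closed surfaces of negative curvature.

Previous work has concentrated on non-existence. Schlenker~\cite{Schlenker01} and G\'alvez--Mart\'inez--Teruel~\cite{GMT} obtained versions of Efimov's theorem in space forms under additional hypotheses. Aledo--Espinar--G\'alvez~\cite{AEG} proved Hilbert-type theorems in $\mathbb{H}^2\times\R$ and $\mathbb{S}^2\times\R$, and Torralbo--Urbano~\cite{TU} found restrictions on the curvature of closed surfaces in homogeneous spaces with $4$-dimensional isometry group. For general ambient spaces, the main result is due to Schlenker~\cite[Thm.~0.2]{Schlenker99}. If $X$ is complete with $K_2\leq\Sec\leq K_3$, it excludes complete surfaces with $K\leq K_1$ when $K_1<\min\{0,K_2\}$, provided that these constants satisfy a pinching inequality and that the gradients of $|K|^{-1/2}$ and of the ambient curvature are bounded. For $K_3\geq0$, the inequality reads
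\begin{equation}\label{eqn:schlenker}
(K_3-K_2)^2<16\,|K_1|\,(K_2-K_1).
\end{equation}

This leaves open all constants above the infimum of the ambient curvature. The standard examples in that range are minimal surfaces in negatively curved manifolds and cosets of non-abelian subgroups, such as the hyperbolic planes in $\mathrm{Sol}_3$. They depend on global features of the ambient space, and they are not available in the Heisenberg group $\Nil$, whose curvature takes both signs and whose $2$-dimensional subgroups are flat. As far as we know, it had not been decided whether Efimov's theorem holds in $\Nil$, or in a compactly supported perturbation of $\R^3$.

We will settle this whole range of constants in every $3$-manifold. Theorem~\ref{thm:local} shows that, if one tangent plane at $p\in X$ has sectional curvature less than $c$, then every small ball about $p$ contains a complete, properly embedded surface with $K<c$. Hence Efimov's theorem can only hold in manifolds with $\Sec\geq0$. If $X$ is complete, there are also immersed examples with finite topology and finite area, see Theorem~\ref{thm:cusps}. It follows that Efimov's theorem characterizes flat metrics within several natural classes, see Corollary~\ref{coro:flat}.

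For closed surfaces we obtain a necessary and sufficient condition. Theorem~\ref{thm:closed} states that a complete $3$-manifold of finite volume contains a closed immersed surface with $K<0$ if and only if it has a negative sectional curvature at some point, and it gives the optimal bound for $\max K$. The region of negative ambient curvature may be arbitrarily small, and genus three always suffices.

Our surfaces are thin neighborhoods of graphs with geodesic edges. The idea of joining horned saddle surfaces along a branching tree goes back to Rozendorn~\cite{Roz61}, who used it to construct a bounded complete surface with $K\leq0$ in $\R^3$; see his survey~\cite{RozSurvey}, which also describes Va\u{\i}gant's surface with four horns. He later obtained bounded complete surfaces in $\R^3$ with $K\leq-1$ that are smooth except at isolated points, where they are of class $C^1$~\cite{Roz83}. If one insists on smoothness, the branching produces flat points instead. Our main observation is that the tangent planes at all these flat points can be brought close to any prescribed plane by a linear map, while keeping enough freedom in the directions of the edges. In a Riemannian manifold, the Gauss equation then supplies the missing curvature exactly where it is needed. No condition on the ambient curvature is required along the edges, which is what allows us to close them up by Poincar\'e recurrence.

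Section~\ref{sec:model} describes the Euclidean model for a vertex, and Section~\ref{sec:nets} explains how to thicken a geodesic graph. Complete and closed surfaces are treated in Sections~\ref{sec:complete} and~\ref{sec:closed}, respectively. In Section~\ref{sec:groups} we produce embedded examples in unimodular metric Lie groups. We do not prove that Efimov's theorem holds whenever $\Sec\geq0$, and our surfaces do not have constant curvature, see Remark~\ref{rmk:open}.

All manifolds and maps are smooth, and $X$ is connected. We write $m(X)$ for the infimum of its sectional curvature. For a surface $\Sigma$ in $X$ with shape operator $S$, the Gauss equation reads
\begin{equation}\label{eqn:gauss}
K=\Sec(T\Sigma)+\det(S).
\end{equation}

\section{Saddle surfaces with six horns}\label{sec:model}

In this section the ambient space is Euclidean, and we denote the Gauss curvature by $K_0$. Recall that the sign of $K_0$ is preserved by linear isomorphisms.

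\subsection{Necks and horns}
Given $M\geq 3b>0$, let $\beta_{M,b}$ be the smooth function equal to $\exp(-M/(b-s))$ for $s<b$ and to zero for $s\geq b$. On $[0,b)$, it satisfies
\begin{equation}\label{eqn:beta}
\beta_{M,b}''=\frac{M}{(b-s)^3}\Bigl(\frac{M}{b-s}-2\Bigr)\beta_{M,b}\geq\frac{M}{b^3}\,\beta_{M,b}.
\end{equation}
We abbreviate $\beta_b=\beta_{3b,b}$.

Let $(s,y)\in\R\times\R^2$ be linear coordinates, not necessarily orthonormal. Consider a family of closed convex curves of positive curvature lying in the planes of constant $s$ and surrounding the axis $y=0$. It is described by a support function $h(s,\theta)$ with $h>0$ and $h+h_{\theta\theta}>0$, and it sweeps out the surface
\[(s,\theta)\mapsto\bigl(s,\,h\,n+h_\theta\,n'\bigr),\qquad n(\theta)=(\cos\theta,\sin\theta).\]
For the metric $\df s^2+|\df y|^2$, a direct computation gives
\[K_0=\frac{-h_{ss}}{(h+h_{\theta\theta})(1+h_s^2)^2}.\]
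Therefore, for any Euclidean metric, $K_0<0$ if and only if $h_{ss}>0$. Such a surface will be called a \emph{neck} if it is defined for $s\in[s_0,s_1]$, with $0<s_0<s_1$, and it satisfies $h_s<0$ and $h_{ss}>0$. A \emph{horn} is a surface of the form $\{|y|=t\beta_b(s),\ a\leq s<b\}$ with $t>0$ and $0<a<b$. Its \emph{tip} is the point $(b,0)$.

\begin{lemma}\label{lem:horn}
Given a neck, let $D\subset\R^2$ be the convex disk bounded by its curve at $s=s_0$, and let $U$ be a neighborhood of $D$. There is a surface of the above type, defined for $s\in[s_0,b)$ and contained in $[s_0,b)\times U$, which has $K_0<0$, agrees with the neck near $s=s_0$, and is a horn near $s=b$.
\end{lemma}

\begin{proof}
Fix an interval $J=[s_*-d,s_*+d]\subset(s_0,s_1)$. Let $\sigma:[s_0,\infty)\to[s_0,s_1]$ be smooth, concave and non-decreasing, with $\sigma(s)=s$ for $s\leq s_*+d$. The function $k(s,\theta)=h(\sigma(s),\theta)$ satisfies $k_s\leq0$ and
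\[k_{ss}=h_{ss}\,\sigma'^2+h_s\,\sigma''\geq0,\]
with strict inequality for $s\leq s_*+d$.

Given a small $\varepsilon>0$, let $\alpha$ be the convolution of $\min\{1,\max\{0,1-\varepsilon(s-s_*)\}\}$ with a fixed non-negative mollifier supported in $[-d,d]$. Then $\alpha$ is non-increasing, it equals $1$ to the left of $J$, it is convex to the right of $J$, and it vanishes for all $s$ larger than some $a$. Moreover, $\|\alpha-1\|_{C^2(J)}=O(\varepsilon)$. Since
\[(\alpha k)_{ss}=\alpha''k+2\alpha'k_s+\alpha k_{ss}\]
and $\alpha'k_s\geq0$, we can fix $\varepsilon$ so that $(\alpha k)_{ss}$ is non-negative everywhere and positive for $s\leq s_*+d$.

Finally, take $b>a$ and a cutoff function $0\leq\chi\leq1$ equal to $0$ to the left of $J$ and to $1$ to its right. Define
\[\widehat h=\alpha k+t\chi\beta_b,\qquad s\in[s_0,b).\]
Clearly $\widehat h>0$ and $\widehat h+\widehat h_{\theta\theta}>0$. If $t>0$ is small, then $\widehat h_{ss}>0$ for $s\leq s_*+d$, and this also holds for larger $s$ by~\eqref{eqn:beta}. We have $\widehat h=h$ near $s_0$ and $\widehat h=t\beta_b$ for $s\geq a$. The inclusion in $[s_0,b)\times U$ follows from $\widehat h\leq h(s_0,\cdot)+t$.
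\end{proof}

\subsection{The model for a vertex}
Let $V$ be a Euclidean vector space of dimension $3$. The following definition involves an absolute constant $\eta>0$, which will be fixed in the proof of Proposition~\ref{prop:model}.

\begin{definition}
Six unit vectors $w_1,\ldots,w_6\in V$ form a \emph{star} adapted to a linear isomorphism $A:\R^3\to V$ if each of the six vectors $\pm e_1,\pm e_2,\pm e_3$ makes an angle less than $\eta$ with one of the $A^{-1}w_j$. The \emph{flat planes} of $A$ are the images by $A$ of the four planes $x_3=\pm x_1\pm x_2$.
\end{definition}

\begin{proposition}\label{prop:model}
Given a star $w_1,\ldots,w_6$ adapted to $A$, there is a bounded embedded surface $P\subset V$, diffeomorphic to a sphere with six punctures, such that:
\begin{enumerate}[label=\emph{(\alph*)}]
\item $K_0<0$ except at eight points. At these points the tangent planes are flat planes of $A$, and near them the second fundamental form satisfies $|\II|^2\leq C|K_0|$ for some constant $C$.
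\item The closure of $P$ is obtained by adding six points $b_jw_j$, with $b_j>0$. Near $b_jw_j$, the surface is a horn of revolution
\[\{sw_j+y:\ y\perp w_j,\ |y|=t_j\beta_{b_j}(s),\ s<b_j\},\]
and $P$ does not meet the half-line $\{sw_j:s\geq b_j\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
We start from the familiar trigonometric approximation of the Schwarz P surface, that is, the zero set of $F=u_1+u_2+u_3$, where $u_i=\cos x_i$. The gradient of $F$ does not vanish on this set. Using $u_1+u_2+u_3=0$, we get
\[K_0=\frac{u_2u_3(1-u_1^2)+u_3u_1(1-u_2^2)+u_1u_2(1-u_3^2)}{|\nabla F|^4}=-\frac{u_1^2+u_2^2+u_3^2}{2|\nabla F|^4}.\]
Since $|\II|^2\leq(u_1^2+u_2^2+u_3^2)/|\nabla F|^2$, we have $|\II|^2\leq C|K_0|$. In the cube $Q=[-\frac{3\pi}{4},\frac{3\pi}{4}]^3$, the curvature only vanishes at the eight points $(\pm\frac\pi2,\pm\frac\pi2,\pm\frac\pi2)$, whose tangent planes are parallel to $x_3=\pm x_1\pm x_2$.

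For $s\in[\frac{3\pi}{4},\frac{7\pi}{8}]$, the section by the plane $x_3=s$ with $|x_1|,|x_2|\leq\pi$ is the curve $u_1+u_2=-\cos s$, where $-\cos s\in(0,1)$. It is a radial graph around the origin that moves strictly inwards as $s$ grows. Its curvature is a positive multiple of
\[u_1(1-u_2^2)+u_2(1-u_1^2)=(u_1+u_2)(1-u_1u_2)>0,\]
so these sections form a neck. They lie in $|x_1|,|x_2|<2$, because $u_i\geq\frac{1}{\sqrt2}-1>\cos2$. By symmetry, there is such a neck on each face of $Q$. As $F$ decreases strictly along the rays from the origin within $Q$, the piece $Z=\{F=0\}\cap Q$ is a radial graph over a sphere with six disks removed.

If $v\in\R^2$ is small, the above neck is also a neck in the coordinates $s=x_3$ and $y=(x_1,x_2)-sv$, whose axis is spanned by $(v,1)$. Indeed, the support function only changes by $-s\langle v,n\rangle$. We fix $\eta\in(0,\frac{\pi}{8})$ so that this applies whenever $(v,1)$ makes an angle less than $\eta$ with $e_3$. Lemma~\ref{lem:horn} continues the neck to a horn about this axis, inside the set
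\[\bigl\{x_3\geq\tfrac{3\pi}{4},\ \ |x_1|,|x_2|\leq2+|v|(x_3-\tfrac{3\pi}{4})\bigr\}\subset\{x_3>\max(|x_1|,|x_2|)\}.\]
We do this on the six faces, with the axes $A^{-1}w_j$. The six cones of the above type are disjoint, so the six continuations and $Z$ form an embedded surface $P'$. The surface $A(P')$ satisfies (a) and (b), except that its horns need not be surfaces of revolution.

To correct this, consider one of the horns of $A(P')$. It is given by $|y|=\rho(s)$ in some linear coordinates $(s,y)$, where $\rho=t\beta_b$. Let $s'=\langle\cdot,w_j\rangle$, so that $s=\lambda s'+\langle\xi,y\rangle$ for some $\lambda>0$ and $\xi\in\R^2$. The sections orthogonal to $w_j$ are given by
\[G(s',y):=|y|-\rho(\lambda s'+\langle\xi,y\rangle)=0.\]
At the tip, $\rho'$ and $\rho\rho''$ tend to zero. Hence the sections close to the tip are radial graphs around $y=0$, and their unit tangent vectors $\tau$ satisfy $\langle\tau,y/|y|\rangle=\rho'\langle\xi,\tau\rangle$. It follows that
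\[|y|\,D^2_yG(\tau,\tau)=1-(\rho'^2+\rho\rho'')\langle\xi,\tau\rangle^2>0,\]
so they have positive curvature. They move strictly inwards because $\partial_{s'}G>0$. We have thus found necks in orthonormal coordinates about $w_j$, arbitrarily close to the tip. We cut the horn at one of them and apply Lemma~\ref{lem:horn} again. The new piece lies in an arbitrarily thin half-cylinder about the axis, so the resulting surface $P$ is embedded and satisfies (a) and (b).
\end{proof}

\section{Thickening geodesic nets}\label{sec:nets}

Throughout this section, $X$ is a Riemannian $3$-manifold, not necessarily complete, and $c\in\R$ is fixed. Geodesics have unit speed.

\subsection{Tubes}
Let $\gamma$ be a geodesic with a parallel orthonormal normal frame $\{V_1,V_2\}$. The \emph{tube} about $\gamma$ with profile $\rho>0$ is the map
\[(s,\theta)\mapsto\exp_{\gamma(s)}\bigl(\rho(s)(\cos\theta\,V_1+\sin\theta\,V_2)\bigr).\]

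\begin{lemma}\label{lem:tube}
There are continuous functions $r,\Lambda:X\to(0,\infty)$ with the following property. Wherever $\rho<r\circ\gamma$, $|\rho'|<1$ and $\rho''\geq0$, the tube is an immersion, its metric is at least $\frac12\df s^2$, its area element is at most $2\rho\,\df s\,\df\theta$, and
\[K\leq\Lambda\circ\gamma-\frac{\rho''}{8\rho}.\]
\end{lemma}

\begin{proof}
In Fermi coordinates $(s,y)$ along $\gamma$, the metric is $\df s^2+|\df y|^2+O(|y|^2)$ and the Christoffel symbols are $O(|y|)$. These bounds, and all those below, are uniform while $\gamma(s)$ stays in a compact set. The tube is $(s,\rho n)$, with $n=(\cos\theta,\sin\theta)$. Its tangent plane is spanned by $Y_1=(1,\rho'n)$ and $Y_2=(0,n')$, and it is the kernel of $\omega=-\rho'\df s+\langle n,\df y\rangle$. The symmetric form $B=\omega(\nabla_\cdot\,\cdot)$ on the tangent plane satisfies
\[B(Y_1,Y_1)=\rho''+O(\rho),\qquad B(Y_2,Y_2)=-\rho^{-1}+O(\rho),\]
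whence $\det(B)\leq-\frac{\rho''}{\rho}(1+O(\rho^2))+O(1)$ in this basis. To obtain $\det(S)$, we must divide by $|\omega|^2$ and by the Gram determinant of $\{Y_1,Y_2\}$. Their product is $(1+\rho'^2)^2(1+O(\rho^2))$, which lies in $[\frac12,5]$ for small $\rho$. By~\eqref{eqn:gauss}, the statement holds with constant $r$ and $\Lambda$ over each compact set. A partition of unity gives continuous functions.
\end{proof}

Set $\Omega=8(\Lambda+|c|)$. By Lemma~\ref{lem:tube}, a tube has $K<c$ as soon as
\begin{equation}\label{eqn:good}
0<\rho<r\circ\gamma,\qquad|\rho'|<1,\qquad\rho''>(\Omega\circ\gamma)\,\rho.
\end{equation}
A \emph{horn profile} along $\gamma$ will be a smooth function $\rho$ on $[a,\infty)$, with $a>0$, which is positive on some interval $[a,b)$, vanishes on $[b,\infty)$, and satisfies
\[\rho<r\circ\gamma,\qquad|\rho'|<1,\qquad\rho''\geq k\rho\qquad\text{on }[a,b],\]
for some constant $k>\max_{[a,b]}\Omega\circ\gamma$. Observe that $\rho$ is then a horn profile along every geodesic whose initial vector is close enough to $\gamma'(0)$ in the unit tangent bundle.

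The next lemma shows that horns can be joined along geodesics of any length, whatever the ambient curvature is in between.

\begin{lemma}\label{lem:edge}~
\begin{enumerate}[label=\emph{(\alph*)}]
\item Let $\gamma:[0,\ell]\to X$ be a geodesic, and let $\rho_0$ and $\rho_1$ be horn profiles along $\gamma$ and along the reversed geodesic, with supports $[a_0,b_0]$ and $[a_1,b_1]$ such that $b_0+b_1<\ell$. There is a function $\rho$ on $[a_0,\ell-a_1]$ satisfying~\eqref{eqn:good} that agrees with $\rho_0(s)+\rho_1(\ell-s)$ near both endpoints.
\item Let $\gamma:[0,\infty)\to X$ be a geodesic with a horn profile $\rho_0$ supported in $[a_0,b_0]$. There is an integrable function $\rho$ on $[a_0,\infty)$ satisfying~\eqref{eqn:good} that agrees with $\rho_0$ near $a_0$.
\end{enumerate}
In both cases, $\rho$ can be chosen to differ from the given profiles by less than any prescribed positive continuous function of $s$.
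\end{lemma}

\begin{proof}
In case (a), take $\varphi(s)=e^{Ms}$ with $M^2>\max\Omega\circ\gamma$. Let $0\leq\chi\leq1$ vanish near $a_0$ and $\ell-a_1$, and be equal to $1$ on a neighborhood of $[b_0,\ell-b_1]$. Define
\[\rho(s)=\rho_0(s)+\rho_1(\ell-s)+t\chi(s)\varphi(s).\]
The closure of $\{\chi\neq1\}$ is a compact set on which the sum of the horn profiles satisfies~\eqref{eqn:good}, so these inequalities persist there for small $t>0$. Where $\chi=1$, the last inequality in~\eqref{eqn:good} holds because it is linear in $\rho$, and the others hold for small $t$.

In case (b), let $f\leq\min\{1,r\circ\gamma\}$ be any positive continuous function. We take
\[\varphi=\sum_{j\geq1}t_j\,\beta_{M_j,j},\]
where $M_j\geq3j$ and $M_j/j^3>\max_{[0,j]}\Omega\circ\gamma$, and where $t_j>0$ is so small that the $j$-th term has $C^j$ norm at most $2^{-j}j^{-1}\min_{[0,j]}f$. This term vanishes for $s\geq j$. Hence $\varphi$ is smooth, positive and integrable, with $\varphi\leq f$ and $|\varphi'|\leq1$. Moreover, $\varphi''>(\Omega\circ\gamma)\varphi$ by~\eqref{eqn:beta}. We conclude as before with $\rho=\rho_0+t\chi\varphi$, where $\chi$ vanishes near $a_0$ and equals $1$ near $[b_0,\infty)$.
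\end{proof}

\subsection{Vertices}
A \emph{$c$-star} at $p\in X$ will be a star in $T_pX$ adapted to some isomorphism $A$ whose four flat planes have sectional curvature less than $c$. This is an open condition on the six unit vectors. One plane of curvature less than $c$ is enough to produce many $c$-stars.

\begin{lemma}\label{lem:stars}
Assume that some plane $\Pi\subset T_pX$ has $\Sec(\Pi)<c$.
\begin{enumerate}[label=\emph{(\alph*)}]
\item If $\{v_1,v_2,v_3\}$ is an orthonormal basis with $v_1,v_2\in\Pi$, then $\pm v_1,\pm v_2,\pm v_3$ form a $c$-star.
\item Given a unit vector $w\in T_pX$, a linear form $\phi$ on $T_pX$ and $\varepsilon>0$, there is a $c$-star containing $w$ whose other five vectors satisfy $|\phi|<\varepsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
The flat planes of $A$ are spanned by $Ae_1\pm Ae_3$ and $Ae_2\pm Ae_3$. In (a), take $Ae_1=v_1$, $Ae_2=v_2$ and $Ae_3=\mu v_3$. The flat planes converge to $\Pi$ as $\mu\to0$.

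In (b), after perturbing $\Pi$ we can assume that $w\notin\Pi$. Choose a basis $\{v_1,v_2\}$ of $\Pi$ with $\phi(v_1)=0$, and set
\[Ae_1=v_1,\qquad Ae_2=\mu v_2,\qquad Ae_3=\mu^2w.\]
The flat planes are spanned by $v_1\pm\mu^2w$ and $v_2\pm\mu w$, so again they converge to $\Pi$ as $\mu\to0^+$. The normalized images of
\[e_3,\qquad\pm e_1,\qquad\pm e_2+\tfrac{\eta}{2}e_1,\qquad-e_3+\tfrac{\eta}{2}e_1\]
form a star adapted to $A$. The first one is $w$, and the other five converge to $\pm v_1/|v_1|$.
\end{proof}

We will now transplant the model of Proposition~\ref{prop:model} to $X$ at a small scale.

\begin{lemma}\label{lem:vertex}
Let $w_1,\ldots,w_6$ be a $c$-star at $p$, and let $\gamma_j$ be the geodesic with $\gamma_j'(0)=w_j$. Let $P\subset T_pX$ be the corresponding model, and let $B$ be a closed ball centered at the origin that contains $\overline P$ in its interior. For every small $\delta>0$, there is an embedding $\psi_\delta:B\to X$, with $\psi_\delta(sw_j)=\gamma_j(\delta s)$ for $s\geq0$, such that:
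\begin{enumerate}[label=\emph{(\alph*)}]
\item $\psi_\delta(P)$ has $K<c$;
\item the $j$-th end of $\psi_\delta(P)$ is the tube about $\gamma_j$ given by the positive part of a horn profile.
\end{enumerate}
The image of $\psi_\delta$ and the supports of the profiles have size $O(\delta)$.
\end{lemma}

\begin{proof}
Let $\Phi_j$ be the Fermi chart that sends $sw_j+y$, with $y\perp w_j$, to the exponential at $\gamma_j(s)$ of the parallel transport of $y$. The map $E_j=\exp_p^{-1}\circ\,\Phi_j$ fixes the line $\R w_j$ near the origin, and $E_j(x)=x+O(|x|^2)$. Choose small disjoint neighborhoods $N_j$ of the tips $b_jw_j$, avoiding the eight flat points and the other five half-axes. Let $\chi_j$ be supported in $N_j$ and equal to $1$ near $b_jw_j$. We define
\[\psi_\delta(x)=\exp_p\Bigl(\delta x+\sum_{j=1}^6\chi_j(x)\bigl(E_j(\delta x)-\delta x\bigr)\Bigr).\]
As $\delta\to0$, the maps $\delta^{-1}\exp_p^{-1}\circ\,\psi_\delta$ converge smoothly to the identity of $B$. Hence $\psi_\delta$ is an embedding and, if $g$ is the metric of $X$, then $g_\delta=\delta^{-2}\psi_\delta^*g$ converges smoothly to the Euclidean metric.

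Near the $j$-th tip we have $\psi_\delta(x)=\Phi_j(\delta x)$. The image of a fixed small part of the horn is therefore the tube with profile $\rho(s)=\delta t_j\beta_{b_j}(s/\delta)$. We can choose this part so that $|\rho'|\leq\frac12$. Since $\rho=O(\delta)$ and $\rho''\geq3(b_j\delta)^{-2}\rho$ by~\eqref{eqn:beta}, this is a horn profile for small $\delta$. In particular, $K<c$ on these six ends.

The rest of $P$ is a compact piece $P_0$. If $S_\delta$ is its shape operator with respect to $g_\delta$, then~\eqref{eqn:gauss} gives
\[K=\Sec\bigl(\df\psi_\delta(T_xP)\bigr)+\delta^{-2}\det(S_\delta),\]
and the first term converges uniformly to the sectional curvature of $T_xP$, regarded as a plane in $T_pX$. Choose $c'<c$ and an open neighborhood $W\subset P_0$ of the flat points, disjoint from the $N_j$, on which this limit is less than $c'$ and $|\II|^2\leq C|K_0|$. On $P_0\setminus W$ we have $\det(S_\delta)\to K_0<0$ uniformly, so $K\to-\infty$ there.

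On $W$, the metric $g_\delta$ is the rescaled metric in normal coordinates, so its Christoffel symbols are $O(\delta^2)$. Up to a positive factor tending to $1$, the second fundamental form with respect to $g_\delta$ is thus $\II+O(\delta^2)$. In a Euclidean orthonormal basis,
\[\det\bigl(\II+O(\delta^2)\bigr)\leq-C^{-1}|\II|^2+C'\delta^2|\II|+C'\delta^4\leq C''\delta^4.\]
It follows that $K\leq c'+o(1)<c$ on $W$.
\end{proof}

\subsection{Nets}
A \emph{$c$-net} will be a connected graph $\Gamma$, whose edges may be half-infinite and whose vertices have valence six, together with a map to $X$. We require this map to send each edge to a geodesic segment or a geodesic half-line, in such a way that the six outgoing directions at each vertex form a $c$-star.

\begin{proposition}\label{prop:net}
Given a $c$-net $\Gamma$, there is an immersed surface $\Sigma$ in $X$ with $K<c$, made of a compact sphere with six holes for each vertex and a tube for each edge, glued according to $\Gamma$. Moreover:
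\begin{enumerate}[label=\emph{(\alph*)}]
\item Every curve crossing the tube about an edge of length $\ell\leq\infty$ has length at least $\ell/4$.
\item If $\Gamma$ has finitely many vertices, then $\Sigma$ is complete and has finite area.
\item If $\Gamma$ is properly embedded in $X$, then $\Sigma$ can be taken properly embedded.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:vertex} at each vertex, with $\delta$ so small that each horn profile is supported in the first quarter of its edge. Then replace the horns by the tubes given by Lemma~\ref{lem:edge}. Items (a) and (b) follow from the bounds on the metric in Lemma~\ref{lem:tube}.

In case (c), we choose the scales so that the sets $\psi_\delta(B)$ are disjoint and locally finite, and so that each meets $\Gamma$ only along the initial segments of its six edges. By Proposition~\ref{prop:model}(b), the portion of each edge beyond the tips only meets the closures of the surfaces $\psi_\delta(P)$ at its endpoints. Near a tip, the modified surface is a surface of revolution with positive profile in Fermi coordinates, so it is embedded. Away from the tips, the tubular neighborhood theorem and the last assertion of Lemma~\ref{lem:edge} allow us to make the tubes embedded, locally finite, and disjoint from each other and from the remaining pieces.
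\end{proof}

\section{Complete surfaces}\label{sec:complete}

Our first theorem is local in the ambient space. As in Rozendorn's construction~\cite{Roz61}, we use a bounded tree all of whose branches have infinite length.

\begin{theorem}\label{thm:local}
Let $X$ be a Riemannian $3$-manifold, and assume that some plane in $T_pX$ has sectional curvature less than $c$. For every sufficiently small $R>0$, the open ball $B(p,R)$ contains a complete, properly embedded surface of genus zero with $K<c$.
\end{theorem}

\begin{proof}
Let $g$ be the metric of $X$ and $f=\operatorname{dist}(p,\cdot)^2$. We take $R$ so small that, at every point $q$ of the closed ball, there is a plane of curvature less than $c$, the map $\exp_q$ is defined and is an embedding on the ball of radius $3R$, and $g\leq\Hess f\leq3g$. For $n\geq0$, set
\[f_n=\frac{nR^2}{n+1},\qquad\Delta_n=f_{n+1}-f_n=\frac{R^2}{(n+1)(n+2)}.\]
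Consider a geodesic $\gamma$ that starts on the sphere $\{f=f_n\}$ and satisfies
\begin{equation}\label{eqn:tangent}
|\df f(\gamma'(0))|<\tfrac12\sqrt{\Delta_n}.
\end{equation}
While it stays in the ball, we have
\[-\tfrac12\sqrt{\Delta_n}\,s+\tfrac12s^2\leq f(\gamma(s))-f_n\leq\tfrac12\sqrt{\Delta_n}\,s+\tfrac32s^2.\]
Hence $\gamma$ reaches $\{f=f_{n+1}\}$ for the first time at some $s=\ell$, with
\begin{equation}\label{eqn:length}
\frac{R}{2(n+2)}\leq\tfrac12\sqrt{\Delta_n}\leq\ell\leq2\sqrt{\Delta_n}<3R,\qquad f\circ\gamma\geq f_n-\tfrac18\Delta_n\ \text{ on }[0,\ell].
\end{equation}
We will call $\gamma|_{[0,\ell]}$ an edge of generation $n$.

We now construct an embedded tree by induction. The root is $p$, where $\df f=0$, and the six edges of generation $0$ follow a $c$-star given by Lemma~\ref{lem:stars}(a). Assume that the edges of generation less than $n$ have been constructed, and let $q\in\{f=f_n\}$ be the final point of one of generation $n-1$. Lemma~\ref{lem:stars}(b), with $\phi=\df f_q$, gives a $c$-star at $q$ that contains the backward direction of this edge and whose other five vectors satisfy~\eqref{eqn:tangent}. These conditions persist under small changes of the five vectors.

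The directions at $q$ whose geodesics, of length less than $3R$, meet a given edge at a point other than $q$ form a set of measure zero: this set is the radial projection of a smooth curve in $T_qX$. We can therefore choose the finitely many edges of generation $n$, one at a time, so that each meets the previous ones only at its initial point.

The result is a $c$-net $\Gamma$ which is an embedded tree. By~\eqref{eqn:length}, each compact subset of $B(p,R)$ meets finitely many edges, so $\Gamma$ is properly embedded in $B(p,R)$. Proposition~\ref{prop:net}, applied in this ball, gives a properly embedded surface $\Sigma$ with $K<c$. It has genus zero because $\Gamma$ is a tree. A divergent curve starting in the piece around $p$ must cross a tube of each generation, so its length is at least $\sum_{n\geq0}\frac{R}{8(n+2)}=\infty$. Hence $\Sigma$ is complete.
\end{proof}

In a complete ambient space, one vertex is enough.

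\begin{theorem}\label{thm:cusps}
Let $X$ be a complete Riemannian $3$-manifold. For every $c>m(X)$, there is a complete immersed sphere with six punctures in $X$ that has finite area and $K<c$.
\end{theorem}

\begin{proof}
Lemma~\ref{lem:stars}(a) gives a $c$-star at some point. The six geodesic half-lines that it determines form a $c$-net, and we apply Proposition~\ref{prop:net}.
\end{proof}

Taking $c<0$ in either theorem, we obtain the following consequence.

\begin{corollary}\label{coro:flat}
If Efimov's theorem holds in a Riemannian $3$-manifold $X$, then $\Sec\geq0$. If, in addition, $X$ is complete and belongs to one of the following classes, then $X$ is flat:
\begin{enumerate}[label=\emph{(\alph*)}]
\item manifolds of non-positive curvature;
\item closed aspherical manifolds;
\item homogeneous manifolds diffeomorphic to $\R^3$;
\item manifolds isometric to $\R^3$ outside compact sets.
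\end{enumerate}
Conversely, Efimov's theorem holds in every complete flat $3$-manifold.
\end{corollary}

\begin{proof}
The first assertion follows from Theorem~\ref{thm:local}, and it settles (a). In cases (b) and (c), the results of Cheeger--Gromoll~\cite{CG} show that the universal cover is the Riemannian product of a Euclidean space and a compact manifold. The compact factor is a point because the cover is contractible. In case (d), the asymptotic volume ratio equals $1$, so $X$ is flat by the equality case of the Bishop--Gromov inequality. The converse is Efimov's theorem~\cite{Efimov}, after lifting to universal covers.
\end{proof}

\section{Closed surfaces}\label{sec:closed}

A geodesic that leaves a vertex need not return to it exactly. However, the surface around a vertex has a definite size, which is fixed before the edges are chosen. It can therefore absorb the error made by an almost closed geodesic of any length.

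\begin{theorem}\label{thm:closed}
Let $X$ be a complete Riemannian $3$-manifold of finite volume.
\begin{enumerate}[label=\emph{(\alph*)}]
\item For every $c>m(X)$, there is a closed orientable surface of genus three immersed in $X$ with $K<c$.
\item Every closed surface immersed in $X$ with non-zero Euler characteristic satisfies $\max K\geq m(X)$.
\end{enumerate}
In particular, $X$ contains a closed immersed surface of negative curvature if and only if it has a negative sectional curvature at some point.
\end{theorem}

\begin{proof}
Item (b) is classical. After passing to a double cover, the surface has a unit normal. If it had no umbilical points, the principal directions would define a line field, and the Euler characteristic would vanish. At an umbilical point $\det(S)\geq0$, so $K\geq m(X)$ by~\eqref{eqn:gauss}.

In order to prove (a), we can assume that $X$ is orientable, since immersions into a double cover project to $X$. Take a $c$-star $\pm v_1,\pm v_2,\pm v_3$ as in Lemma~\ref{lem:stars}(a), and fix a surface $\psi_\delta(P)$ as in Lemma~\ref{lem:vertex}. For each vector $w$ of the star, let $\rho_w$ be the horn profile, with support $[a_w,b_w]$. We truncate the corresponding horn at some $a_w'\in(a_w,b_w)$. This leaves a compact sphere with six holes $\Sigma_0$, on which $K<c$.

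Given a unit vector $\widetilde w$, possibly based at another point, let $\gamma_{\widetilde w}$ be its geodesic. As $\widetilde w\to w$, and for a suitable choice of normal frames, the tube about $\gamma_{\widetilde w}$ with profile $\rho_w|_{[a_w,a_w']}$ converges smoothly to the corresponding collar of $\Sigma_0$. We interpolate between the two parametrizations, in a chart and with a fixed cutoff function of $s$. This gives an immersion of $\Sigma_0$ which is unchanged off the collar and agrees with the tube about $\gamma_{\widetilde w}$ near $s=a_w'$. Since $\Sigma_0$ is compact, there is an open neighborhood $O_w$ of $w$ in the unit tangent bundle such that this immersion still has $K<c$ for all $\widetilde w\in O_w$. We can also assume that $\rho_w$ is a horn profile along $\gamma_{\widetilde w}$. The six collars are disjoint, so they can be modified independently.

For $i\in\{1,2,3\}$, the set $O_i=O_{v_i}\cap(-O_{-v_i})$ is an open neighborhood of $v_i$. The geodesic flow preserves the Liouville measure, which is finite and positive on non-empty open sets. By Poincar\'e's recurrence theorem, there is a geodesic $\gamma_i:[0,\ell_i]\to X$ such that
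\[\gamma_i'(0)\in O_i,\qquad\gamma_i'(\ell_i)\in O_i,\qquad\ell_i>b_{v_i}+b_{-v_i}.\]
We adapt the collar of $v_i$ to the vector $\gamma_i'(0)\in O_{v_i}$, and the collar of $-v_i$ to the vector $-\gamma_i'(\ell_i)\in O_{-v_i}$. Lemma~\ref{lem:edge}(a), applied to the profiles restricted to $s\geq a'_{\pm v_i}$, joins these two boundary circles by a tube about $\gamma_i$ with $K<c$.

The three tubes and $\Sigma_0$ form a closed surface with Euler characteristic $-4$. The exterior normal of $\Sigma_0$ extends to the tubes as the normal pointing away from their axes. The surface is thus two-sided, hence orientable, and it has genus three.

Finally, a closed surface with $K<0$ has negative Euler characteristic by the Gauss--Bonnet theorem, so the last assertion follows from (a) and (b).
\end{proof}

\begin{remark}
If $X$ is closed and $c<0$, the surfaces in Theorem~\ref{thm:closed} satisfy the gradient bounds in Schlenker's theorem~\cite[Thm.~0.2]{Schlenker99} by compactness. Consequently, in every closed $3$-manifold, and in each of its covers, the conclusion of that theorem fails for all $K_1\in(m(X),0)$.
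\end{remark}

\section{Embedded examples in unimodular metric Lie groups}\label{sec:groups}

Let $G$ be a simply connected unimodular Lie group of dimension $3$ with a left-invariant metric. Milnor~\cite[\S4]{Milnor} showed that there is a left-invariant orthonormal frame that diagonalizes the Ricci tensor and satisfies
\[[E_2,E_3]=\lambda_1E_1,\qquad[E_3,E_1]=\lambda_2E_2,\qquad[E_1,E_2]=\lambda_3E_3,\]
for some constants $\lambda_i$. In dimension $3$, the extreme sectional curvatures are attained on planes orthogonal to eigenvectors of the Ricci tensor. Hence $m(G)$ is attained on a plane spanned by two of the $E_i$. Koszul's formula gives $\nabla_{E_i}E_i=0$, so the subgroups $t\mapsto\exp(tE_i)$ are geodesics.

\begin{theorem}\label{thm:groups}
Let $G$ be as above and let $c>m(G)$.
\begin{enumerate}[label=\emph{(\alph*)}]
\item If $G$ is not compact, it contains a properly embedded sphere with six punctures that has finite area and $K<c$.
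\item If $G=\SU(2)$, it contains a closed embedded surface of genus five with $K<c$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:stars}(a), the vectors $\pm E_1,\pm E_2,\pm E_3$ form a $c$-star at every point. We will check that the three subgroups form a properly embedded net, so that Proposition~\ref{prop:net} applies.

If some $\lambda_i$ vanishes, say $\lambda_3=0$, then $E_1$ and $E_2$ span an abelian ideal. In this case $G=\R^2\rtimes\R$ and the three subgroups are the coordinate axes.

If the $\lambda_i$ are non-zero and do not have the same sign, then $G=\widetilde{\SL}_2(\R)$. This group has no non-trivial compact subgroups, so its non-trivial one-parameter subgroups are properly embedded lines. We can assume that $\lambda_1\lambda_2>0$. For $i\in\{1,2\}$, the map $\ad(E_i)$ then has two non-zero real eigenvalues, so the fixed space of $\Ad(\exp(tE_i))$ is $\R E_i$ for all $t\neq0$. As $\Ad(\exp(sE_j))$ fixes $E_j$, the three lines only meet at the identity. This proves (a).

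If the $\lambda_i$ are non-zero and have the same sign, then $G=\SU(2)$. The three subgroups are circles, any two of which meet exactly at $\pm1$. They form an embedded graph with two vertices and six edges, and the boundary of a neighborhood of this graph has genus five.
\end{proof}

\begin{example}[Heisenberg group]\label{ex:nil}
In $\Nil$ we have $\lambda_1=\lambda_2=0$ and $\lambda_3=2\tau\neq0$, and the sectional curvatures fill the interval $[-3\tau^2,\tau^2]$. Besides the surfaces in Theorem~\ref{thm:groups}, there are periodic ones. Let $L$ be the lattice generated by $\exp(E_1)$ and $\exp(E_2)$, so that $L\backslash\Nil$ is a circle bundle over a square torus. The subgroups generated by $E_1$ and $E_2$ project to closed geodesics lying over the two standard circles of the torus, and the one generated by $E_3$ projects to a fiber. These three curves form an embedded net with one vertex.

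For every $c>-3\tau^2$, Proposition~\ref{prop:net} gives a closed embedded surface of genus three in $L\backslash\Nil$ with $K<c$. The constant is optimal by Theorem~\ref{thm:closed}(b). The preimage of this surface is properly embedded in $\Nil$, and its second fundamental form is bounded together with all its derivatives.
\end{example}

\begin{example}[Berger spheres]
Take $\lambda_1=\lambda_2=\frac{\kappa}{2\tau}$ and $\lambda_3=2\tau$, with $\kappa>0$. The extreme sectional curvatures are $\tau^2$ and $\kappa-3\tau^2$, and the Ricci eigenvalues are $2\tau^2$ and $\kappa-2\tau^2$. Torralbo and Urbano~\cite[Thm.~2]{TU} ruled out closed surfaces with $K<\min\{0,\kappa-4\tau^2\}$. Theorems~\ref{thm:closed} and~\ref{thm:groups} show that closed surfaces with $K<0$ exist if and only if $\kappa<3\tau^2$, in which case they can be taken embedded and with $\max K$ arbitrarily close to $\kappa-3\tau^2$. For $2\tau^2<\kappa<3\tau^2$, the ambient space has positive Ricci curvature.
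\end{example}

\begin{remark}\label{rmk:open}
The bound $m(X)$ is optimal for closed surfaces with non-zero Euler characteristic, but we do not claim that it is optimal for complete non-compact ones. In $\Nil$, Example~\ref{ex:nil} realizes every bound $K\leq K_1$ with $K_1>-3\tau^2$. On the other hand, \eqref{eqn:schlenker} excludes $K_1<-\frac12(3+\sqrt{13})\tau^2$ under Schlenker's gradient hypothesis. Our results do not cover the interval in between, nor do they decide whether $\Nil$ contains a complete surface of constant negative curvature.
\end{remark}

\end{document}
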